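\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\td}{\widetilde}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{Step #1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Imry--Ma criterion for first-order transitions in the sparse stochastic block model}
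\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study community detection on $\Z^d$ when the average degree is bounded and the rate of edges decays like $|x|^{-d-\alpha}$ beyond a range $R$. On the complete graph, competition between fixed points of belief propagation can make the mutual information non-differentiable. We prove that these first-order transitions survive on $\Z^d$ at large but finite $R$ whenever $\alpha<d/2$, for assortative and disassortative models with any number of communities. The exponent is sharp in dimensions one and two: there, if $\alpha>d/2$, the mutual information is differentiable in the density of revealed labels for every $R$. The proof uses neither contours nor a symmetry between the phases. It iterates, over infinitely many length scales, a variational formula for the effect of adding a layer of long edges to a given block model.
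\end{abstract}

\section{Introduction}

\subsection{Informal summary of the main results}

Each site $u\in\Z^d$ carries a label $\sigma_u\in\{1,\ldots,q\}$. The labels are independent, with a common law $\pi$ of full support. We fix a symmetric $q\times q$ matrix $K$ with entries in $(0,1]$ and an exponent $\alpha>0$. Writing $|x|$ for the supremum norm, we set, for $R\ge1$,
\begin{equation}
J_R(x):=c_R\,(1+|x|/R)^{-d-\alpha}\,\1_{\{x\neq0\}},\qquad \sum_{x\in\Z^d}J_R(x)=1.
\end{equation}
Given the labels, the number of edges between $u$ and $v$ is a Poisson random variable with mean
\begin{equation}
t\,J_R(u-v)\,K(\sigma_u,\sigma_v),
\end{equation}
independently over pairs. We observe the edges, and each label is also revealed independently with probability $1-e^{-h}$. The model is called \emph{assortative} if $K$ is positive definite, and \emph{disassortative} if $K$ is negative definite on vectors whose coordinates sum to zero. Every non-trivial symmetric block model is of one of these two types.

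Let $i_R(t,h)$ be the mutual information per site between the labels and the observations, in the limit of large boxes. It is concave in $h$, and its right derivative
\begin{equation}
s_R(t,h):=\partial_h^+i_R(t,h)
\end{equation}
is the entropy left in one label when slightly more labels are revealed. A \emph{first-order transition} is a discontinuity of $s_R$.

The usual sparse block model lives on the complete graph. The cavity method describes its mutual information through the fixed points of a distributional recursion \cite{DKMZ}. Dominguez and Mourrat \cite{DM} proved, for two communities, that the limit is given by such a fixed point if it exists. The limit was identified for disassortative models in \cite{CKPZ,DM1}, and for two symmetric communities in \cite{YP}, where the non-trivial fixed point is shown to be unique. With more communities there can be several fixed points \cite{GP}, and a first-order transition occurs when the best one changes. This is the mechanism behind community detection below the Kesten--Stigum threshold \cite{AS,BMNN}.

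We ask whether these transitions are a feature of the complete graph alone. When the network has a geometry, as in \cite{ABS,EM}, different regions can select different fixed points, and the entropy may then vary continuously through spatial mixtures. The heuristic of Imry and Ma \cite{IM} suggests when this happens. In a box of side $\ell$, the randomness of the observations favors one fixed point by an amount of order $\ell^{d/2}$. Disagreeing with the surroundings costs at least of order $\ell^{d-\alpha}$. We confirm the resulting prediction.
\begin{enumerate}
\item If $\alpha<d/2$ and $R$ is large, then $s_R$ is always close to the entropy of a single optimal fixed point. In particular, a jump between two fixed points on the complete graph produces a true jump on $\Z^d$.
\item If $d\le2$ and $\alpha>d/2$, then $s_R(t,\cdot)$ is continuous for every $R$.
\end{enumerate}

The first statement is our main contribution. The second adapts the argument of Aizenman and Wehr \cite{AW}. The closest precedents for the first concern the random field Ising model, with short-range interactions \cite{BK,DZ} and with long-range interactions \cite{COP,DHM}. These works use contours at low temperature, and the two phases are exchanged by a spin flip. In our setting the posterior measure is frustrated, the phases are only known implicitly, and no symmetry relates them. Without disorder, the persistence of mean-field first-order transitions at large range was proved for several models in \cite{LMP,BCC}. The analogous question for glasses with randomly pinned particles is discussed, non-rigorously, in \cite{CB}.

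The proof adds the edges one length scale at a time. We show that the effect of one layer of long edges is given by a variational problem, in which the shorter edges form an arbitrary reference model. This is in the spirit of the theorem of Lebowitz and Penrose \cite{LP}. We then show that the optimizer of this problem avoids any narrow range of parameters over which the entropy of the reference model drops. Each layer therefore turns a steep drop into a much steeper one. The inequality $\alpha<d/2$ is what makes the error of each step smaller than the weight of the next layer.

Our results leave some cases open. We do not treat $d=2$ with $\alpha=1$. Nor do we treat $d\ge3$ with $\alpha\ge d/2$ or with finite-range kernels, where surface tension should preserve the transition. For $d\ge5$, the condition $\alpha<d/2$ does allow kernels with finite variance.

\subsection{Precise statement of the main results}

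Let $\M_\pi$ be the set of probability measures with mean $\pi$ on the simplex of probability vectors in $\R^q$. It is compact for the weak topology. Let $\M_+$ be the set of finite non-negative measures on $[0,1]^q$. We write $\Ent$ for the Shannon entropy and $g(z):=z\log z-z$, so that $-1\le g\le0$ on $[0,1]$. For $\nu\in\M_\pi$, we denote by $K\nu\in\M_+$ the image of $\nu$ under $m\mapsto Km$, and we set
\begin{equation}
S(\nu):=\int\Ent(m)\ud\nu(m),\quad G(\nu,\mu):=\iint g(m\cdot x)\ud\nu(m)\ud\mu(x),\quad H(\nu):=\frac12G(\nu,K\nu).
\end{equation}
We also use $G$ and $H$ for signed measures.

A measure $\mu\in\M_+$ describes side information on a label $\sigma\sim\pi$: we observe a Poisson point process $\Pi$ with intensity $x(\sigma)\ud\mu(x)$. We call $\mu$ a \emph{field}. Define
\begin{equation}
Z(a):=\pi(a)\,e^{-\int x(a)\ud\mu(x)}\prod_{x\in\Pi}x(a),\qquad \psi(\mu):=\E\log\sum_aZ(a),
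\end{equation}
and let $\Lambda(\mu)\in\M_\pi$ be the law of the posterior $Z/\sum_aZ(a)$. If $e_1,\ldots,e_q$ is the canonical basis and $\rho:=\sum_a\delta_{e_a}$, then the field $h\rho$ reveals the label with probability $1-e^{-h}$. The mean-field recursion and functional are
\begin{equation}
\Gamma_{t,h}(\nu):=\Lambda(h\rho+tK\nu),\qquad \Par_{t,h}(\nu):=\psi(h\rho+tK\nu)-tH(\nu).
\end{equation}
A fixed point of $\Gamma_{t,h}$ is \emph{optimal} if it maximizes $\Par_{t,h}$ among all fixed points. The set
\begin{equation}
\cS(t,h):=\{S(\nu)\mid\nu\text{ is an optimal fixed point of }\Gamma_{t,h}\}
\end{equation}
is compact and non-empty.

\begin{theorem}\label{t.main}
Suppose that the model is assortative or disassortative, and that $0<\alpha<d/2$. If $R_j\to\infty$ and $(t_j,h_j)\to(t,h)$ with $t>0$ and $h_j\ge0$, then every limit point of $s_{R_j}(t_j,h_j)$ belongs to $\cS(t,h)$.
\end{theorem}

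Convergence of $i_R$ would only place these limit points in the convex hull of $\cS(t,h)$, and only for $h>0$. The theorem excludes mixtures even when the parameters are tuned with $R$, and this forces a discontinuity.

\begin{corollary}\label{c.kink}
Under the assumptions of Theorem~\ref{t.main}, let $t,h>0$, and suppose that $a<b$ belong to $\cS(t,h)$ and that $(a,b)\cap\cS(t,h)=\emptyset$. There is $h_R\to h$ such that $i_R(t,\cdot)$ is not differentiable at $h_R$ for all large $R$. Its derivative jumps there by at least $b-a-o(1)$.
\end{corollary}

The next theorem shows that the exponent $d/2$ cannot be improved in low dimension.

\begin{theorem}\label{t.rounding}
Suppose that $d=1$ and $\alpha\ge1/2$, or that $d=2$ and $\alpha>1$. For all $K$, $R$ and $t$, the function $i_R(t,\cdot)$ is continuously differentiable on $(0,\infty)$.
\end{theorem}

The first step of our induction shows that optimal fixed points do describe the complete graph. Let $I_N(t,h)$ be the mutual information of the model on $N$ sites in which $J_R$ is replaced by $1/N$, and let $\sigma,\sigma'$ be independent with law $\pi$.

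\begin{proposition}\label{p.mf}
For all $K$, $d$, $\alpha$ and $t,h\ge0$,
\begin{equation}\label{e.mf}
\lim_{N\to\infty}\frac{I_N(t,h)}N=\lim_{R\to\infty}i_R(t,h)=\frac t2\,\E g(K(\sigma,\sigma'))-h-\max_{\nu=\Gamma_{t,h}(\nu)}\Par_{t,h}(\nu).
\end{equation}
\end{proposition}

In the language of \cite{DM}, the relevant critical point is the one with the largest value. This is consistent with the counterexample in \cite{DM}, which concerns the supremum over all measures.

We now exhibit models to which Corollary~\ref{c.kink} applies. Suppose that $K\pi$ is a constant vector, with entries $\bar k$, so that degrees carry no information. Then $\delta_\pi$ is a fixed point of $\Gamma_{t,0}$, and we let $t_c$ be the supremum of the values of $t$ for which it is optimal. For symmetric models, $t_c$ is the threshold for weak recovery on the complete graph, by Proposition~\ref{p.mf} and \cite{MSS}. Let $\lambda$ be the second largest modulus of an eigenvalue of the stochastic matrix $K(a,b)\pi(b)/\bar k$. The Kesten--Stigum threshold is $t_{\mathrm{KS}}:=1/(\bar k\lambda^2)$.

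\begin{corollary}\label{c.KS}
Under the assumptions of Theorem~\ref{t.main}, suppose that $K\pi$ is constant and that $t_c<t_{\mathrm{KS}}$.
\begin{enumerate}
\item There are $c>0$ and $t_R\to t_c$ such that, for all large $R$, the function $s_R(\cdot,0)$ has a jump of size at least $c$ at $t_R$.
\item For every $t<t_c$ close enough to $t_c$ and all large $R$, the function $i_R(t,\cdot)$ is not differentiable on $(0,\infty)$.
\end{enumerate}
\end{corollary}

We check in Section~\ref{s.KS} that $t_c<t_{\mathrm{KS}}$ for five symmetric communities close to the planted coloring model. It also holds for symmetric assortative models with $\lambda<1/2$ and $q$ large. On $\Z$, these models therefore have a first-order transition in $h>0$, for some $t$ and $R$, if and only if $\alpha<1/2$.

\subsection{Organization of the paper}

Section~\ref{s.mono} introduces a variational problem over a general reference model and establishes its monotonicity properties. Section~\ref{s.conc} proves concentration of block averages of the posterior marginals. In Section~\ref{s.layer}, this is used to compute the effect of one layer of long edges and to prove Proposition~\ref{p.mf}. The induction over scales is carried out in Section~\ref{s.scales}, which proves Theorem~\ref{t.main} and Corollary~\ref{c.kink}. Theorem~\ref{t.rounding} and Corollary~\ref{c.KS} are proved in Sections~\ref{s.rounding} and~\ref{s.KS}.

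\section{Monotonicity properties of the free energy}\label{s.mono}

In this section we work with finite models. We record the derivatives of their free energy, define the variational problem associated with a reference model, and prove the two inequalities that drive the induction.

\subsection{Derivatives and comparison of fields}

Let $T$ be a set of $n$ sites, let $W$ be a symmetric non-negative matrix on $T$ with zero diagonal, and let $\mu\in\M_+$. Given independent labels with law $\pi$, we observe independent Poisson variables $N_{uv}$ with means $W(u,v)K(\sigma_u,\sigma_v)$. We also observe independent Poisson processes $\Pi_u$ with intensities $x(\sigma_u)\ud\mu(x)$. The free energy is $F(W,\mu):=n^{-1}\E\log Z$, where
\begin{equation}\label{e.Z}
Z:=\sum_{\omega\in\{1,\ldots,q\}^T}\prod_{u}\Big[\pi(\omega_u)e^{-\int x(\omega_u)\ud\mu}\prod_{x\in\Pi_u}x(\omega_u)\Big]\prod_{\{u,v\}}K(\omega_u,\omega_v)^{N_{uv}}e^{-W(u,v)K(\omega_u,\omega_v)}.
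\end{equation}
By Bayes' formula, the mutual information between the labels and the observations is
\begin{equation}\label{e.IF}
I=\sum_{\{u,v\}}W(u,v)\,\E g(K(\sigma,\sigma'))+n\int\E g(x(\sigma))\ud\mu(x)-nF(W,\mu).
\end{equation}
We write $\langle\cdot\rangle$ for the posterior average and $m_u$ for the posterior law of $\sigma_u$. We say that $W$ is \emph{homogeneous} if it is preserved by a transitive group of permutations of $T$. In that case $m_u$ has the same law $\Lambda_W(\mu)\in\M_\pi$ at every site, and we set $S_W(\mu):=S(\Lambda_W(\mu))$. Expanding in the number of observed points shows that $F$ and $\Lambda_W$ are continuous in $\mu$.

Adding an edge between $u$ and $v$ multiplies $Z$ by $\langle K(\sigma_u,\sigma_v)\rangle$. Given the observations, this average is also the rate at which such an edge appears. The same remark applies to the fields. Hence, with $\mu_r:=(1-r)\mu+r\mu'$,
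\begin{equation}\label{e.der}
\frac{\partial(nF)}{\partial W(u,v)}=\E g\big(\langle K(\sigma_u,\sigma_v)\rangle\big),\qquad \frac{\mathrm d}{\mathrm dr}F(W,\mu_r)=G\big(\Lambda_W(\mu_r),\mu'-\mu\big).
\end{equation}
Since $G(\nu,\rho)=-1-S(\nu)$, we have in particular
\begin{equation}\label{e.derh}
\partial_hF(W,\mu+h\rho)=-1-S_W(\mu+h\rho),\qquad \partial_h\frac In=S_W(\mu+h\rho).
\end{equation}
Moreover $0\le\partial I/\partial W(u,v)\le1$. Cutting a large box into smaller ones therefore shows that $i_R$ exists. It also shows that $i_R$ is the limit of the mutual information per site on large tori, with $J_R$ truncated at any diverging distance.

For measures of equal mass, we write $\nu\preceq\nu'$ if $\int\phi\ud\nu\le\int\phi\ud\nu'$ for every continuous convex $\phi$. By Strassen's theorem \cite{St}, this is equivalent to the existence of a martingale coupling. The least and greatest elements of $\M_\pi$ are $\delta_\pi$ and $\nu_\top:=\sum_a\pi(a)\delta_{e_a}$, and monotone sequences in $\M_\pi$ converge. For fields, we write $\mu\preceq\mu'$ if $\mu'=\mu_1+\mu_2$, where $\mu_2\in\M_+$ and $\mu_1$ dominates $\mu$ in the previous sense. This relation is stable under sums, and $\nu\preceq\nu'$ implies $K\nu\preceq K\nu'$.

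\begin{lemma}\label{l.order}
Let $W$ be homogeneous.
\begin{enumerate}
\item If $\mu\preceq\mu'$, then $\Lambda_W(\mu)\preceq\Lambda_W(\mu')$.
\item If $\mu\preceq\mu'$ and $\nu\preceq\nu'$, then $G(\nu'-\nu,\mu'-\mu)\ge0$.
\item If $\mu$ and $\mu'$ are comparable, then $F(W,\mu')\ge F(W,\mu)+G(\Lambda_W(\mu),\mu'-\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x,x')$ be a martingale coupling of $\mu$ and $\mu_1$. From a process with intensity $x'(\sigma)\ud\mu'(x')$, delete the points coming from $\mu_2$, and replace each remaining point $x'$ by a sample of $x$ given $x'$. The result has intensity $x(\sigma)\ud\mu(x)$. The observations for $\mu$ are thus a randomized function of those for $\mu'$, which gives (1).

For (2), it suffices that $m\mapsto\int g(m\cdot x)\ud(\mu'-\mu)(x)$ be convex. The contribution of $\mu_2$ is convex because $g$ is. The rest is the integral of $(m\cdot x')\log\frac{m\cdot x'}{m\cdot x}$ against the coupling, and $(z',z)\mapsto z'\log(z'/z)$ is jointly convex. Finally, (3) follows from (1), (2) and \eqref{e.der}.
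\end{proof}

\subsection{The variational problem over a reference model}

For homogeneous $W$, $\tau\ge0$ and $\mu\in\M_+$, we define
\begin{equation}
\Gamma^W_{\tau,\mu}(\nu):=\Lambda_W(\mu+\tau K\nu),\qquad \Par^W_{\tau,\mu}(\nu):=F(W,\mu+\tau K\nu)-\tau H(\nu).
\end{equation}
The map $\Gamma^W_{\tau,\mu}$ is continuous and increasing, so its fixed points form a non-empty compact set. We let $\Phi_W(\tau,\mu)$ be the maximum of $\Par^W_{\tau,\mu}$ on this set, and call the maximizers \emph{optimal for} $(W,\tau,\mu)$. The choice $W=0$, $\mu=h\rho$ gives the objects of the introduction.

\begin{lemma}\label{l.sub}
\begin{enumerate}
\item If $\nu$ and $\Gamma^W_{\tau,\mu}(\nu)$ are comparable, then $\Phi_W(\tau,\mu)\ge\Par^W_{\tau,\mu}(\nu)$.
\item Let $\nu$ be a fixed point of $\Gamma^W_{\tau,\mu}$. If $\tau'\ge\tau$ and $\mu'\succeq\mu$, or if $\tau'\le\tau$ and $\mu'\preceq\mu$, then
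\begin{equation}\label{e.sub}
\Phi_W(\tau',\mu')\ge\Par^W_{\tau,\mu}(\nu)+(\tau'-\tau)H(\nu)+G(\nu,\mu'-\mu).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu':=\Gamma^W_{\tau,\mu}(\nu)$. By Lemma~\ref{l.order},
\[
\Par^W_{\tau,\mu}(\nu')-\Par^W_{\tau,\mu}(\nu)\ge\tau\big(G(\nu',K\nu'-K\nu)-H(\nu')+H(\nu)\big)=\tau H(\nu'-\nu)\ge0.
\]
The iterates of $\nu$ are monotone and converge to a fixed point, which proves (1). In the setting of (2), the measure $\nu$ is comparable with $\Gamma^W_{\tau',\mu'}(\nu)$. Thus $\Phi_W(\tau',\mu')\ge\Par^W_{\tau',\mu'}(\nu)$, and Lemma~\ref{l.order}(3) gives \eqref{e.sub}.
\end{proof}

We will use three consequences of \eqref{e.sub}. First, $\Phi_W$ changes by at most $|\tau'-\tau|$ when $\tau$ is replaced by $\tau'$, and by at most the mass of a non-negative measure added to $\mu$. Second, $\Phi_W$ is convex in $\tau$, with subgradient $H(\nu)$ for every optimal $\nu$. Third, $h\mapsto-h-\Phi_W(\tau,\mu+h\rho)$ is concave, with supergradient $S(\nu)$ for every $\nu$ that is optimal at the field $\mu+h\rho$.

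The next lemma is the source of the discontinuity. At an optimal fixed point, the reference model is almost insensitive to revealing labels at a rate $u\ll\tau$.

\begin{lemma}\label{l.repel}
Let $\nu$ be optimal for $(W,\tau,\mu)$, let $u>0$, and set $\nu':=\Lambda_W(\mu+\tau K\nu+u\rho)$. Then $\nu\preceq\nu'$ and
\begin{equation}
\tau H(\nu'-\nu)\le(1+\log q)\,u.
\end{equation}
\end{lemma}

\begin{proof}
Let $y:=\mu+\tau K\nu$. Since $\nu=\Lambda_W(y)$, we have $\nu\preceq\nu'$, and therefore $\nu'\preceq\Gamma^W_{\tau,\mu+u\rho}(\nu')$. Lemmas~\ref{l.sub}(1) and~\ref{l.order}(3), followed by \eqref{e.derh}, yield
\begin{align*}
\Phi_W(\tau,\mu+u\rho)&\ge F(W,y+u\rho)+\tau G(\nu',K\nu'-K\nu)-\tau H(\nu')\\
&\ge F(W,y)-(1+\log q)u-\tau H(\nu)+\tau H(\nu'-\nu).
\end{align*}
By optimality, $F(W,y)-\tau H(\nu)=\Phi_W(\tau,\mu)$. By \eqref{e.sub} and the negativity of $G(\cdot,\rho)$, this is at least $\Phi_W(\tau,\mu+u\rho)$.
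\end{proof}

The assumption on $K$ in Theorem~\ref{t.main} is only used through the following estimate.

\begin{lemma}\label{l.coercive}
If the model is assortative or disassortative, there is $c>0$ such that, for all $\nu\preceq\nu'$ in $\M_\pi$,
\begin{equation}
H(\nu'-\nu)\ge c\,\big(S(\nu)-S(\nu')\big)^8.
\end{equation}
\end{lemma}

\begin{proof}
Let $(m_1,m_1+\xi_1)$ and $(m_2,m_2+\xi_2)$ be independent copies of a martingale coupling of $\nu$ and $\nu'$. For $i,j\in\{0,1\}$, set $z_{ij}:=(m_1+i\xi_1)\cdot K(m_2+j\xi_2)$, and let $r:=z_{10}z_{01}/z_{00}$. These variables are bounded away from zero and infinity, and $\E r=\E z_{11}$. The martingale property gives
\[
2H(\nu'-\nu)=\E\Big[z_{11}\log\frac{z_{11}}r-z_{11}+r\Big]\ge c\,\E(z_{11}-r)^2,
\]
where
\[
z_{11}-r=\xi_1\cdot K\xi_2-\frac{(\xi_1\cdot Km_2)(m_1\cdot K\xi_2)}{m_1\cdot Km_2}.
\]
Suppose that $m_1=m_2$, and that $\xi_1=\xi_2$ is a unit vector whose coordinates sum to zero. The last expression is then positive in the assortative case, by the Cauchy--Schwarz inequality, and negative in the disassortative case. By compactness, we can split the set of pairs $(m,\xi/|\xi|)$ into finitely many cells, depending only on $K$, so that $|z_{11}-r|\ge c|\xi_1||\xi_2|$ whenever both pairs lie in the same cell. Hence
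\[
H(\nu'-\nu)\ge c\sum_{\text{cells}}\big(\E|\xi_1|^2\1_{\text{cell}}\big)^2\ge c'\big(\E|\xi_1|^2\big)^2.
\]
The entropy is $\frac12$-H\"older on the simplex, so $S(\nu)-S(\nu')\le C(\E|\xi_1|^2)^{1/4}$.
\end{proof}

\section{Concentration of block averages}\label{s.conc}

In this section we show that the endpoints of a long edge behave like independent samples from the marginal law. As in \cite{Mon,CKPZ,BP}, this holds after revealing a few labels. For blocks of $M$ sites, we need it to hold as soon as the revealed fraction is much larger than $M^{-1/2}$, since this is where the exponent $d/2$ comes from.

Let $\kappa>0$ be the smallest entry of $K$. For $D>0$, let $\M_D$ be the set of fields of total mass at most $D$ of the form $h\rho+\mu'$, with $h\ge0$ and $\mu'$ supported in $[\kappa,1]^q$. Consider a weight matrix $W'$ whose rows all sum to $\tau>0$. We call it \emph{$(M,\theta)$-regular} if $T$ can be partitioned into blocks of $M$ sites so that
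\begin{equation}
\sum_v|W'(u,v)-\overline W(u,v)|\le\theta\tau\qquad\text{for all }u,
\end{equation}
where $\overline W$ is obtained by averaging $W'$ over each pair of blocks. The matrix $\overline W$ is symmetric, and its rows sum to $\tau$.

In this section and the next, $W$ and $W'$ are preserved by a common transitive group, their row sums are at most $D$, and $W'$ is $(M,\theta)$-regular. Constants depend only on $q$, $K$ and $D$. We set $W_s:=W+(s/\tau)W'$ for $s\in[0,\tau]$.

\begin{proposition}\label{p.conc}
Let $\mu\in\M_D$, $s\in[0,\tau]$ and $\eta\in(0,1]$. Set $p:=\Lambda_{W_s}(\mu)$ and $\Delta:=S_{W_s}(\mu)-S_{W_s}(\mu+\eta\rho)$. Then
\begin{equation}
\big|\partial_sF(W_s,\mu)-H(p)\big|\le C\Big(\theta+\Big(\Delta+\frac1{\eta\sqrt M}\Big)^{\frac1{q+1}}\Big).
\end{equation}
\end{proposition}

The main step concerns the following averages, defined for a block $B$ and $x\in[\kappa,1]^q$:
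\[
\zeta_B(x):=\frac1M\sum_{u\in B}g(m_u\cdot x)-G(p,\delta_x).
\]

\begin{lemma}\label{l.block}
For every $x\in[\kappa,1]^q$, we have $\frac Mn\sum_B\E|\zeta_B(x)|\le C\big(\Delta+\frac1{\eta\sqrt M}\big)$.
\end{lemma}

\begin{proof}
For a union of blocks $A$, let $X_A$ be the logarithm of \eqref{e.Z} after the field $\eta\delta_x$ has been added at the sites of $A$. Let $L_A$ be the conditional expectation of $X_A-X_\emptyset$ given the original observations.

\step{1: bounds on $L_A$} We apply \eqref{e.der} conditionally on the original observations. Since $g$ is convex, Jensen's inequality gives
\[
L_A\ge\eta\sum_{u\in A}g(m_u\cdot x).
\]
For any $\eta'\le\eta$, the observations from $\eta'\delta_x$ can be simulated from those from $\eta\rho$. Let $m_u'$ be the marginal for the field $\mu+\eta\rho$. Since $x\le1$, the log-sum inequality gives
\[
\E g(m_u'\cdot x)-\E g(m_u\cdot x)\le\E\sum_ax(a)\Big(m_u'(a)\log\frac{m_u'(a)}{m_u(a)}-m_u'(a)+m_u(a)\Big)\le\Delta.
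\]
Therefore $\E L_A\le\eta|A|(G(p,\delta_x)+\Delta)$, and we obtain
\begin{equation}\label{e.LA}
\eta M\sum_{B\subset A}\zeta_B(x)\le L_A-\E L_A+\eta n\Delta.
\end{equation}

\step{2: concentration of $L_A$} We remove from \eqref{e.Z} the factors $\pi(\sigma_u)$ of the revealed sites, which does not change $X_A-X_\emptyset$. Condition on the labels and on the set of revealed sites. The other observations form a Poisson process of total intensity at most $Cn$, and adding a point changes $X_A$ by at most $\log(1/\kappa)$. Write this process as a superposition of $n$ independent processes of intensity at most $C$. Exposing them one by one gives martingale increments with bounded exponential moments.

Now change the label or the revealed status of one site $u$. The Poisson processes can be coupled so that they differ by at most $C$ points on average. The logarithm of the weight of $\omega$ in \eqref{e.Z}, without the prior and the revealed labels, depends on $\omega_u$ by at most $C$ times one plus the number of points at $u$. So the conditional expectation of $X_A$ changes by at most $C$. Combining the two martingale bounds gives
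\[
\E e^{\beta(X_A-\E X_A)}\le e^{C\beta^2n}\qquad\text{for }|\beta|\le c.
\]
By the Jensen and Cauchy--Schwarz inequalities, $L_A$ satisfies the same bound with different constants. There are $2^{n/M}$ choices of $A$, so the choice $\beta=c/\sqrt M$ gives $\E\max_A(L_A-\E L_A)\le Cn/\sqrt M$.

\smallskip
We apply \eqref{e.LA} to the union of the blocks on which $\zeta_B(x)>0$. Since $\E\zeta_B(x)=0$, we have $\E|\zeta_B(x)|=2\E\zeta_B(x)_+$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.conc}]
We may assume that $\eta\sqrt M\ge1$. By \eqref{e.der}, up to an error of at most $\theta$, the derivative $\partial_sF$ equals
\begin{equation}\label{e.avg}
\frac1{2n\tau}\sum_{u,v}\overline W(u,v)\,\E g\big(\langle K(\sigma_u,\sigma_v)\rangle\big).
\end{equation}
Fix a site $u$ and a block $B$. With probability $1-e^{-\eta M}\ge1/2$, the field $\eta\rho$ reveals a label in $B$. By retaining one such label at random, we see that
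\[
\frac1M\sum_{v\in B}I(\sigma_u;\sigma_v\mid\text{observations})\le2\Delta.
\]
The function $g$ is Lipschitz on $[\kappa,1]$. By Pinsker's inequality, we can therefore replace $\langle K(\sigma_u,\sigma_v)\rangle$ by $m_u\cdot Km_v$ in \eqref{e.avg}, at a cost of $C\sqrt\Delta$.

The average of $g(m_u\cdot Km_v)$ over $u\in B$ is $G(p,\delta_{Km_v})+\zeta_B(Km_v)$, and the first term has expectation $2H(p)$. The function $\zeta_B$ is $C$-Lipschitz. Applying Lemma~\ref{l.block} on a grid of mesh $\epsilon\in(0,1]$ gives
\[
\frac Mn\sum_B\E\sup_x|\zeta_B(x)|\le C\epsilon+C\epsilon^{-q}\Big(\Delta+\frac1{\eta\sqrt M}\Big).
\]
It remains to optimize over $\epsilon$.
\end{proof}

\section{Adding a layer of long edges}\label{s.layer}

The goal of this section is the following formula. Its error term does not depend on the number of sites, and depends on the reference model only through $D$.

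\begin{proposition}\label{p.layer}
For every $\mu\in\M_D$ and every integer $Q\ge1$,
\begin{equation}\label{e.layer}
\big|F(W+W',\mu)-\Phi_W(\tau,\mu)\big|\le C\Big(\frac{Q^2}{\sqrt M}+\tau\theta+\tau Q^{-\frac1{q+1}}\Big).
\end{equation}
\end{proposition}

We first compare the model with a spatially coupled one, by a variant of the adaptive interpolation of \cite{BM}. We then solve the coupled model by the shift argument developed for threshold saturation in coding theory \cite{YJNP,KYMP}. The idea of using spatial coupling to analyze an uncoupled model is due to \cite{GMU}.

\subsection{Comparison with a spatially coupled model}

Fix integers $w\ge3$ and $M'\ge1$, and set $A(j):=\frac1{2w}\1_{\{1\le|j|\le w\}}$. Place $M'$ copies of the weighted set $(T,W)$ at each position $z\in\Z/w^2\Z$. Between every site of a copy at $z$ and every site of a copy at $z+j$, add the weight $sA(j)/(nM')$. We refer to the resulting edges as \emph{long}, and denote by $\td F(s,\mu)$ the free energy of this model. The model is homogeneous. Its matrix of long edges has row sums $s$, and it is $(M,0)$-regular for the blocks of the copies. Proposition~\ref{p.conc} therefore applies to it.

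\begin{lemma}\label{l.compare}
For all $w$ and $M'$, the difference $|F(W+W',\mu)-\td F(\tau,\mu)|$ is bounded by the right side of \eqref{e.layer}.
\end{lemma}

\begin{proof}
We may assume that $Q^2\le\sqrt M$, and we set $\eta:=Q/\sqrt M$. Let $\epsilon>0$ divide $\tau$, and let $s_i:=\tau-i\epsilon$. For $0\le j\le Q$, we define fields recursively by
\[
\mu^j_0:=\mu+j\eta\rho,\qquad \mu^j_{i+1}:=\mu^j_i+\frac\epsilon2K\big(p^j_i+\td p^j_i\big).
\]
Here $p^j_i$ and $\td p^j_i$ are the marginal laws of the two models at the parameters $(s_i,\mu^j_i)$. All these fields belong to $\M_{2D+q}$. By Lemma~\ref{l.order}(1) and induction on $i$,
\begin{equation}\label{e.ordered}
\mu^j_i+\eta\rho\preceq\mu^{j+1}_i.
\end{equation}
Let $\Delta^j_i$ and $\td\Delta^j_i$ be the corresponding values of $\Delta$ in Proposition~\ref{p.conc}. By \eqref{e.ordered}, we have $\Delta^j_i\le S(p^j_i)-S(p^{j+1}_i)$, so that $\sum_{j<Q}\Delta^j_i\le\log q$. The same holds for $\td\Delta^j_i$.

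Set $E^j_i:=F(W_{s_i},\mu^j_i)-\td F(s_i,\mu^j_i)$. We use \eqref{e.der} and the identity $\frac12G(p-\td p,Kp+K\td p)=H(p)-H(\td p)$ to write
\[
E^j_{i+1}-E^j_i=\epsilon\big(H(p^j_i)-\partial_sF\big)-\epsilon\big(H(\td p^j_i)-\partial_s\td F\big)+O(\epsilon^2).
\]
The constant in $O(\epsilon^2)$ depends on the two finite models, but not on $i$, $j$ or $\epsilon$. When $s_i=0$, the coupled model consists of independent copies of the reference model, so $E^j_i=0$.

We sum over $i$, average over $j<Q$, and apply Proposition~\ref{p.conc} and Jensen's inequality. Letting $\epsilon\to0$, we obtain
\[
\frac1Q\sum_{j<Q}|E^j_0|\le C\tau\big(\theta+Q^{-\frac1{q+1}}\big).
\]
Finally, \eqref{e.derh} gives $|E^0_0-E^j_0|\le CQ\eta=CQ^2/\sqrt M$.
\end{proof}

\subsection{Free energy of the coupled model}

We now fix the reference model and the field $\mu$. For $s\in(0,\tau)$, let $\nu^*$ be optimal for $(W,s,\mu)$. We consider the recursion on profiles $\nu:\Z\to\M_\pi$ given by
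\begin{equation}\label{e.rec}
\nu(z)\longleftarrow\Lambda_W\big(\mu+sK\bar\nu(z)\big),\qquad \bar\nu(z):=\sum_jA(j)\,\nu(z+j).
\end{equation}
We apply it for $z\ge1$, keeping $\nu(z)=\nu^*$ for $z\le0$.

If we start from $\delta_\pi$ on $\{z\ge1\}$, the iterates increase, stay below $\nu^*$, and are non-increasing in $z$. If we start from $\nu_\top$, they decrease, stay above $\nu^*$, and are non-decreasing in $z$. Let $\nu^-(z)$ and $\nu^+(z)$ be the two limit profiles. Their limits $\nu^\pm_\infty$ as $z\to+\infty$ are fixed points of $\Gamma^W_{s,\mu}$, and $\nu^-_\infty\preceq\nu^-(z)\preceq\nu^+(z)\preceq\nu^+_\infty$ for every $z$.

\begin{lemma}\label{l.shift}
We have $\Par^W_{s,\mu}(\nu^\pm_\infty)\ge\Phi_W(s,\mu)-s/(2w)$. Consequently, if $\Phi_W(\cdot,\mu)$ is differentiable at $s$, then $H(\nu^\pm_\infty)\to\partial_s\Phi_W(s,\mu)$ as $w\to\infty$.
\end{lemma}

\begin{proof}
We drop the sign, and set $y(z):=\mu+sK\bar\nu(z)$. For $z\ge1$, we have $\Lambda_W(y(z))=\nu(z)$. For $z\le0$, the measure $\Lambda_W(y(z))$ lies on the same side of $\nu(z)=\nu^*$ as $y(z+1)$ does of $y(z)$. In both cases Lemma~\ref{l.order} gives
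\begin{equation}\label{e.shift}
F(W,y(z+1))-F(W,y(z))\ge G\big(\nu(z),y(z+1)-y(z)\big).
\end{equation}
Let $d_z:=\nu(z+1)-\nu(z)$, so that $\nu(z)=\nu^*+\sum_{z'<z}d_{z'}$. The right side of \eqref{e.shift}, summed over $z\in\Z$ and divided by $s$, equals
\[
G(\nu^*,K\nu_\infty-K\nu^*)+\sum_{z',z''}G(d_{z'},Kd_{z''})\sum_{j<z''-z'}A(j).
\]
The terms $G(d_{z'},Kd_{z''})$ are non-negative and symmetric, and their sum is $2H(\nu_\infty-\nu^*)\le2$. The terms $G(\nu^*,Kd_z)$ have a constant sign. This justifies the rearrangement.

After symmetrization, the last coefficient becomes $\frac12(1-A(z''-z'))\ge\frac12(1-\frac1{2w})$. The display is thus at least $H(\nu_\infty)-H(\nu^*)-\frac1{2w}$. The left side of \eqref{e.shift} sums to $F(W,\mu+sK\nu_\infty)-F(W,\mu+sK\nu^*)$, which proves the first claim.

By \eqref{e.sub}, it follows that $\Phi_W(s',\mu)\ge\Phi_W(s,\mu)+(s'-s)H(\nu_\infty)-s/(2w)$ for all $s'\ge0$. This implies the second claim.
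\end{proof}

\begin{lemma}\label{l.coupled}
We have $\lim_{w\to\infty}\limsup_{M'\to\infty}|\td F(\tau,\mu)-\Phi_W(\tau,\mu)|=0$.
\end{lemma}

\begin{proof}
We modify the coupled model at the positions $\{1-w,\ldots,0\}$ in two ways. In the \emph{seeded} model, all labels at these positions are known in advance. Its free energy $\td F^-$ is defined through \eqref{e.IF}, with the mutual information conditioned on these labels. In the \emph{cut} model, with free energy $\td F^+$, the long edges touching these positions are removed. Both free energies are within $C/w$ of $\td F$, and their derivatives in $s$ are given by \eqref{e.der}.

\step{1: reduction to the recursion} Fix two distinct copies, and a site in each. Call two copies adjacent if a long edge is observed between them, and explore up to distance $r$ from the two given copies. As $M'\to\infty$, the empirical distribution of the label configurations at each position converges to $\pi^{\otimes T}$. The explored region, with its labels and observations, therefore converges in total variation to two independent multi-type Poisson trees whose nodes are copies of $T$.

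On such a tree, suppose that the marginals computed from the subtrees at position $z+j$ have law $\nu(z+j)$. The long edges to these subtrees then act on each site of a parent at position $z$ exactly as the field $sK\bar\nu(z)$. So the marginal laws obey \eqref{e.rec}. In the seeded model they equal $\nu_\top$ at the modified positions. In the cut model, the terms of $\bar\nu(z)$ from these positions are omitted.

Discarding the observations outside the explored region can only decrease $\E g(\langle K(\sigma_u,\sigma_v)\rangle)$. This leads to $r$ iterations started from $\delta_\pi$. Revealing the labels of all copies at distance at least $r$ can only increase the same quantity. Given these labels, the unexplored observations affect the inner copies only through absent long edges. Those leading outside contribute the same factor as on the tree, up to $o(1)$, by the law of large numbers. Those between two inner copies have total weight $O(1/M')$. This leads to $r$ iterations started from $\nu_\top$.

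\step{2: comparison with the half-line} An unmodified position $z\in\{1,\ldots,w^2-w\}$ only interacts with positions in $\{1-w,\ldots,w^2\}$, and those outside $\{1,\ldots,w^2-w\}$ are all modified. By induction on $r$, the iterates from $\delta_\pi$ in the seeded model dominate those defining $\nu^-$. Likewise, the iterates from $\nu_\top$ in the cut model are dominated by those defining $\nu^+$. We let $M'\to\infty$ and then $r\to\infty$. Since $G(\nu,K\nu')$ is increasing in both arguments, we get
\[
\liminf_{M'\to\infty}\partial_s\td F^-(s,\mu)\ge H(\nu^-_\infty),\qquad \limsup_{M'\to\infty}\partial_s\td F^+(s,\mu)\le H(\nu^+_\infty)+\frac Cw.
\]
These derivatives are bounded, and $\td F(0,\mu)=F(W,\mu)=\Phi_W(0,\mu)$. We integrate over $s\in(0,\tau)$ and conclude by Lemma~\ref{l.shift} and Fatou's lemma.
\end{proof}

Proposition~\ref{p.layer} follows from Lemmas~\ref{l.compare} and~\ref{l.coupled}. To apply it on a torus, we note that a translation-invariant matrix $W'(u-v)$ is $(\ell^d,\theta)$-regular whenever $\ell$ divides the side of the torus and
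\begin{equation}\label{e.reg}
\sum_x|W'(x+z)-W'(x)|\le\theta\tau\qquad\text{for all }|z|\le2\ell.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p.mf}]
We assume $t>0$, and apply Proposition~\ref{p.layer} with $W=0$. On the complete graph there is a single block, so $M=N$ and $\theta=O(1/N)$, and we take $Q\asymp N^{1/8}$. On a torus whose side is a large power of two, let $W'$ be $tJ_R$ truncated at distance $R^2$. Then \eqref{e.reg} holds with $\ell\asymp\sqrt R$ a power of two and $\theta=O(R^{-1/2})$, and we take $Q\asymp R^{1/16}$. In both cases $\tau\to t$ and the error in \eqref{e.layer} tends to zero. The identity \eqref{e.IF} then gives \eqref{e.mf}.
\end{proof}

\section{Induction over scales}\label{s.scales}

In this section we prove Theorem~\ref{t.main}. We split the kernel into layers, in such a way that the error made in adding one layer is much smaller than the weight of the next. We then propagate an interval of forbidden entropies from each layer to the next.

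\subsection{Decomposition of the kernel}

Assume that $\alpha<d/2$, that $R$ is large, and that $t$ stays in a compact subset of $(0,\infty)$. Constants may now depend on this set, on $d$ and on $\alpha$. Define
\begin{equation}
\beta:=\frac{d-2\alpha}{d+6},\qquad \gamma:=\frac\beta{q+1},\qquad \ell_0:=R,\qquad \ell_{k+1}:=\ell_k^{1+\gamma/(2\alpha)}.
\end{equation}
Let $W^0$ be the restriction of $tJ_R$ to $\{|x|\le\ell_1\}$. For $k\ge1$, let $W^k$ be its restriction to $\{\ell_k<|x|\le\ell_{k+1}\}$. The total weight $\tau_k$ of $W^k$ satisfies
\begin{equation}\label{e.tau}
\tau_k\asymp(R/\ell_k)^\alpha,\qquad \tau_{k+1}\asymp\tau_k\,\ell_k^{-\gamma/2},
\end{equation}
and $\tau_0-t\to0$ as $R\to\infty$. Summing the increments of $W^k$ along lattice lines, including its jumps at the boundary of its support, gives
\begin{equation}\label{e.var}
\sum_x|W^k(x+z)-W^k(x)|\le C\tau_k|z|/\ell_k.
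\end{equation}
When working at level $k$, we use any torus whose side is a power of two larger than $10\ell_{k+1}$. We write $F_k$ and $S_k$ for the free energy and the entropy of the model with weights $W^0+\cdots+W^k$. We also set
\[
\Phi_k(\mu):=\Phi_{W^0+\cdots+W^{k-1}}(\tau_k,\mu),
\]
where the reference matrix is zero for $k=0$.

\begin{lemma}\label{l.error}
For all $k\ge0$ and $\mu\in\M_D$, we have $|F_k(\mu)-\Phi_k(\mu)|\le e_k$, where $e_k:=C\tau_{k+1}\ell_k^{-\gamma/2}$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{p.layer} with $Q\asymp\ell_k^\beta$ and with dyadic blocks of side $\asymp\ell_k^{1-\beta}$. By \eqref{e.reg} and \eqref{e.var}, we can take $\theta\le C\ell_k^{-\beta}$. The choice of $\beta$ gives
\[
\frac{Q^2}{\sqrt M}\asymp\ell_k^{2\beta-d(1-\beta)/2}=\ell_k^{-\alpha-\beta}\le C\tau_k\ell_k^{-\beta}.
\]
The error in \eqref{e.layer} is thus at most $C\tau_k\ell_k^{-\gamma}$, and we conclude with \eqref{e.tau}.
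\end{proof}

\subsection{Propagation of a forbidden interval}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $[a,b]\subset\R$ be disjoint from $\cS(t,h)$. Since $\cS(t,h)$ is closed, it suffices to show that $s_{R_j}(t_j,h_j)\notin(a+o(1),b-o(1))$ as $j\to\infty$. We use the decomposition above with $R=R_j$ and with $t_j$ in place of $t$. For $r>0$, let $\U(r):=h_j\rho+\M_r$.

\step{1: the first layer} There is $r>0$ such that, for all large $j$ and all $\mu\in\U(2r)$, no fixed point that is optimal for $(0,\tau_0,\mu)$ has entropy in $[a,b]$. Otherwise we could find such fixed points along a sequence with $(\tau_0,\mu)\to(t,h\rho)$. The functions $\Lambda$ and $\psi$ are continuous, and the optimal values converge by Lemma~\ref{l.sub}. A limit point would therefore be an optimal fixed point of $\Gamma_{t,h}$ with entropy in $[a,b]$.

We now set
\[
\delta_k:=\ell_k^{-\gamma/20},\qquad u_k:=2e_k/\delta_k,
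\]
and, starting from $(a_0,b_0,r_0):=(a,b,2r)$,
\[
a_{k+1}:=a_k+2\delta_k,\qquad b_{k+1}:=b_k-\delta_k,\qquad r_{k+1}:=r_k-\tau_{k+1}-qu_k.
\]
The three sums $\sum_k\delta_k$, $\sum_ku_k$ and $\sum_k\tau_{k+1}$ tend to zero as $R\to\infty$. For large $j$, we thus have $r_k\ge r$ for all $k$. We prove the following two statements by induction.
\begin{itemize}
\item[$(\mathrm A_k)$] If $\mu\in\U(r_k)$, then no optimal fixed point in the definition of $\Phi_k(\mu)$ has entropy in $[a_k,b_k]$.
\item[$(\mathrm B_k)$] If $\mu\in\U(r_k-qu_k)$ and $S_k(\mu)\le b_k-\delta_k$, then $S_k(\mu+2u_k\rho)\le a_k+\delta_k$.
\end{itemize}
We have just proved $(\mathrm A_0)$.

\step{2: $(\mathrm A_k)$ implies $(\mathrm B_k)$} Consider the concave functions
\[
f(u):=-u-F_k(\mu+u\rho),\qquad \phi(u):=-u-\Phi_k(\mu+u\rho).
\]
They differ by at most $e_k$, and $f'(u)=S_k(\mu+u\rho)$. Let $\nu$ be optimal for $\Phi_k(\mu+u_k\rho)$, so that $S(\nu)$ is a supergradient of $\phi$ at $u_k$. Since $2e_k/u_k=\delta_k$,
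\[
S(\nu)\le\frac{\phi(u_k)-\phi(0)}{u_k}\le f'(0)+\delta_k\le b_k.
\]
By $(\mathrm A_k)$, this forces $S(\nu)<a_k$. It follows that
\[
f'(2u_k)\le\frac{f(2u_k)-f(u_k)}{u_k}\le S(\nu)+\delta_k\le a_k+\delta_k.
\]

\step{3: $(\mathrm B_k)$ implies $(\mathrm A_{k+1})$} Let $\mu\in\U(r_{k+1})$. Suppose that $\nu$ is optimal for $\Phi_{k+1}(\mu)$, and that $S(\nu)\in[a_{k+1},b_{k+1}]$. The field $y:=\mu+\tau_{k+1}K\nu$ belongs to $\U(r_k-qu_k)$, and $S_k(y)=S(\nu)\le b_k-\delta_k$. Let $\nu'$ be the marginal law of the level-$k$ model with field $y+2u_k\rho$. By $(\mathrm B_k)$, we have $S(\nu')\le a_k+\delta_k\le S(\nu)-\delta_k$. Lemmas~\ref{l.repel} and~\ref{l.coercive} then give
\[
c\,\tau_{k+1}\delta_k^8\le\tau_{k+1}H(\nu'-\nu)\le Cu_k\le C'\tau_{k+1}\,\delta_k^{9},
\]
where we used $\ell_k^{-\gamma/2}=\delta_k^{10}$. Since $\delta_k\le R^{-\gamma/20}$, this is impossible once $R$ exceeds a constant that does not depend on $k$.

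\step{4: passing to the limit} Fix a large $j$, and let $a':=\lim_ka_k$ and $b':=\lim_kb_k$. These are $a+o(1)$ and $b-o(1)$ as $j\to\infty$. Suppose that $s_{R_j}(t_j,h_j)\in(a',b')$. By right-continuity, there is $u\in(0,r/(2q))$ such that $s_{R_j}(t_j,\cdot)$ maps $[h_j,h_j+3u]$ into $(a',b')$.

As $k\to\infty$, the mutual information per site of the level-$k$ model converges to $i_{R_j}(t_j,\cdot)$. By concavity and \eqref{e.derh}, we have for all large $k$ that
\[
S_k\big((h_j+u)\rho\big)<b'\le b_k-\delta_k\qquad\text{and}\qquad S_k\big((h_j+2u)\rho\big)>a'\ge a_k+\delta_k.
\]
Since $u_k\to0$, this contradicts $(\mathrm B_k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.kink}]
The elements of $\cS(t,h')$ are supergradients at $h'$ of the right side of \eqref{e.mf}. They are therefore at least $b$ for $h'<h$, and at most $a$ for $h'>h$. Fix a small $\epsilon>0$. By Theorem~\ref{t.main} and compactness, for all large $R$, the function $s_R(t,\cdot)$ avoids $[a+\epsilon,b-\epsilon]$ on $[h-\epsilon,h+\epsilon]$. It is above this interval at $h-\epsilon$, and below it at $h+\epsilon$. Being monotone, it jumps over it.
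\end{proof}

\section{Rounding in low dimension}\label{s.rounding}

In this section we prove Theorem~\ref{t.rounding}, following the strategy of \cite{AW}. Its assumptions ensure that, for large cubes $B$,
\begin{equation}\label{e.cross}
\sum_{u\in B,\,v\notin B}J_R(u-v)\le C\sqrt{|B|},
\end{equation}
where $C$ may depend on $R$. We show that labels at infinity then carry no information on a given site.

\begin{proof}[Proof of Theorem~\ref{t.rounding}]
Fix $h>0$. Let $\D$ denote all the observations on $\Z^d$, and let $\D_r$ consist of $\D$ and the labels outside $[-r,r]^d$. Let $m_u$ be the law of $\sigma_u$ given $\D$, and let $m'_u$ be the limit as $r\to\infty$ of its law given $\D_r$. This limit exists by reverse martingale convergence. The variables $\chi_u:=\Ent(m_u)-\Ent(m'_u)$ are bounded and form a stationary ergodic family, with mean $\bar\chi\ge0$.

\step{1: the mean $\bar\chi$ vanishes} Let $B$ be a cube. Change the rate of revealed labels to $h'$ inside $B$, and denote the corresponding expectation by $\E_{h'}$. The set of revealed sites is observed and is independent of the labels, so the formulas for the posterior laws do not depend on $h'$. For $r$ large, let
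\[
X_r(h'):=\Ent(\sigma_B\mid\D)-\Ent(\sigma_B\mid\D_r).
\]
Without the edges leaving $B$, the labels inside and outside $B$ would be conditionally independent. So $X_r$ is at most the information carried by these edges, and \eqref{e.cross} gives $0\le X_r(h')\le Ct\sqrt{|B|}$.

As in \eqref{e.derh}, we have $-X_r'(h')=\sum_{u\in B}\big(\Ent(\sigma_u\mid\D)-\Ent(\sigma_u\mid\D_r)\big)$. Fix $L>0$. Integrating and letting $r\to\infty$, we obtain
\begin{equation}\label{e.AW}
\int_{h-L/\sqrt{|B|}}^h\E_{h'}\sum_{u\in B}\chi_u\ud h'\le Ct\sqrt{|B|}.
\end{equation}
Over this range of $h'$, the density of the modified law with respect to the original one is bounded in $L^2$, uniformly in large $B$. Here we used that $h>0$. By the ergodic theorem, $\E_{h'}|B|^{-1}\sum_{u\in B}\chi_u$ therefore converges to $\bar\chi$, uniformly in $h'$. Then \eqref{e.AW} gives $L\bar\chi\le Ct$. Since $L$ is arbitrary, $\bar\chi=0$.

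\step{2: differentiability} On a large torus, the entropy of $\sigma_0$ given the observations is at most its entropy given only the observations inside $[-r,r]^d$. It is also at least $\Ent(\sigma_0\mid\D_r)-o(1)$. Both bounds are continuous in $h$. By \eqref{e.derh}, they therefore bound both one-sided derivatives of $i_R(t,\cdot)$ at $h$. As $r\to\infty$, their difference tends to $\bar\chi=0$. A differentiable concave function is continuously differentiable.
\end{proof}

\section{Transitions below the Kesten--Stigum threshold}\label{s.KS}

In this section we assume that $K\pi$ is constant, and we prove Corollary~\ref{c.KS}. The required gap in the entropies of fixed points comes from the local stability of $\delta_\pi$, a form of the robust non-reconstruction of \cite{JM}.

\begin{lemma}\label{l.gap}
For every $t_1<t_{\mathrm{KS}}$, there are $h_1>0$ and $a<b<\Ent(\pi)$ such that no fixed point of $\Gamma_{t,h}$ with $t\le t_1$ and $h\le h_1$ has entropy in $[a,b]$. If $h=0$, every fixed point other than $\delta_\pi$ has entropy less than $a$.
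\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(\pi)$, and set $X(\nu):=\int\|m/\pi-1\|^2\ud\nu(m)$. This quantity is comparable to $\Ent(\pi)-S(\nu)$, up to constants depending on $\pi$. Let $N$ be a Poisson variable with mean $t\bar k$. Let $(m_i)$ be independent samples from $\nu$, and set $\epsilon_i:=Km_i/\bar k-1$. Then $\pi\cdot\epsilon_i=0$, $\E\epsilon_i=0$ and $\E\|\epsilon_i\|^2\le\lambda^2X(\nu)$. With $Y:=\prod_{i\le N}(1+\epsilon_i)$, we have
\[
X(\Gamma_{t,0}(\nu))=\E\frac{\|Y-\pi\cdot Y\|^2}{\pi\cdot Y}.
\]
The entries of $1+\epsilon_i$ are bounded away from zero and infinity. Expanding the product shows that the ratio equals
\[
\Big\|\sum_i\epsilon_i\Big\|^2+O\Big(C^N\sum_{i\ne j}\sum_k\|\epsilon_i\|\|\epsilon_j\|\|\epsilon_k\|\Big).
\]
Revealing the label with probability at most $h$ adds at most $Ch$. Hence, for $t\le t_1$,
\[
X(\Gamma_{t,h}(\nu))\le\frac{t_1}{t_{\mathrm{KS}}}X(\nu)+CX(\nu)^{3/2}+Ch.
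\]
Every fixed point therefore satisfies $X(\nu)\le C'h$ or $X(\nu)\ge c$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.KS}]
Fix $t_1\in(t_c,t_{\mathrm{KS}})$, and take $h_1$, $a$ and $b$ from Lemma~\ref{l.gap}. We have $t_c>0$, since $S(\Gamma_{t,0}(\nu))\ge\Ent(\pi)-t$ for every $\nu$.

The function $\Phi_0(t,0)-tH(\delta_\pi)$, with reference matrix zero, is convex and non-negative. It vanishes exactly on $[0,t_c]$. If $0<t<t_c$, every optimal $\nu$ therefore satisfies $H(\nu)=H(\delta_\pi)$. Since $K\pi$ is constant, $H(\nu)-H(\delta_\pi)=H(\nu-\delta_\pi)$. Lemma~\ref{l.coercive} then gives $\cS(t,0)=\{\Ent(\pi)\}$. If $t_c<t\le t_1$, then $\delta_\pi$ is not optimal, so $\cS(t,0)\subset[0,a)$.

By Theorem~\ref{t.main} and compactness, $s_R$ avoids $[a,b]$ on $[t_c/2,t_1]\times[0,h_1]$ for all large $R$. For each small $\epsilon>0$ and all large $R$, we also have $s_R(t_c-\epsilon,0)>b$ and $s_R(t_c+\epsilon,0)<a$. The function $s_R(\cdot,0)$ is non-increasing, so this proves (1).

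Letting $t\downarrow t_c$ shows that $\cS(t_c,0)$ contains a value less than $a$. By concavity in $h$, it follows that $\cS(t_c,h_1)\subset[0,a)$. Limits of optimal fixed points are optimal, so $\cS(t,h_1)\subset[0,a)$ for all $t$ close to $t_c$. For such $t<t_c$ and all large $R$, the right-continuous function $s_R(t,\cdot)$ is above $b$ at $0$, is below $a$ at $h_1$, and avoids $[a,b]$ in between. This proves (2).
\end{proof}

We end by checking that the assumption $t_c<t_{\mathrm{KS}}$ can hold. Let $\iota$ be the mutual information of a pair with law $\pi(a)K(a,b)\pi(b)/\bar k$. For $t\le t_c$ and $h=0$, the right side of \eqref{e.mf} equals $t\bar k\iota/2$. It cannot exceed $\Ent(\pi)$. Therefore $t_c<t_{\mathrm{KS}}$ as soon as
\begin{equation}\label{e.crit}
\iota>2\lambda^2\Ent(\pi),
\end{equation}
a criterion in the spirit of the first-moment bounds of \cite{BMNN}.

For five symmetric communities, as the diagonal of $K$ tends to zero, the two sides of \eqref{e.crit} tend to $\log(5/4)>0.22$ and $(\log5)/8<0.21$. For symmetric assortative models we have $\iota\ge\lambda\log q-\log2$, so \eqref{e.crit} holds for every $\lambda\in(0,1/2)$ once $q$ is large.

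\end{document}
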